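\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ep}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sN}{\mathsf N}
\newcommand{\sX}{\mathsf X}
\newcommand{\sa}{\mathsf a}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Yang--Mills fields and extremal surfaces]{Yang--Mills fields concentrating on time-like extremal surfaces in Minkowski spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

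\begin{abstract}
We construct smooth solutions of the $SU(2)$ Yang--Mills equations in the Minkowski space of dimension $1+n+4$ which concentrate, with the profile of an instanton, on a prescribed closed time-like extremal surface of dimension $1+n$. For strings and orientable membranes, this holds on every compact time interval on which the surface is smooth and embedded. For $n\ge3$ and a trivial normal bundle, it holds as long as a suitable solution of a linear wave equation on the surface has no zero. The proof rests on a symmetric hyperbolic form of the equations, obtained by combining the energy with the minors of the curvature, whose coefficients stay bounded as the size of the instanton tends to zero.
\end{abstract}
\maketitle

\section*{Introduction}

Let $n\ge1$ and $N=n+4$. On the Minkowski space $\R^{1+N}$, with metric $g$ of signature $(-,+,\dots,+)$, let $A$ be a connection with values in the imaginary quaternions $\mathfrak{su}(2)=\im\HH$. We write $F=dA+A\wedge A$, $\nabla=\partial+[A,\cdot]$ and $\langle p,q\rangle=\re(\bar pq)$. The Yang--Mills equations and their energy-momentum tensor are
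\begin{equation}\label{YM}
\nabla^\mu F_{\mu\nu}=0,\qquad
\cT_{\mu\nu}=\langle F_{\mu\kappa},F_\nu{}^{\kappa}\rangle-\tfrac14g_{\mu\nu}\langle F_{\kappa\iota},F^{\kappa\iota}\rangle .
\end{equation}
The instanton of size $\ell$ \cite{BPST,At} is the connection $\im(\bar y\,dy)/(\ell^2+|y|^2)$ on $\HH=\R^4$, with curvature
\begin{equation}\label{inst}
B_\ell=\frac{\ell^2\,d\bar y\wedge dy}{(\ell^2+|y|^2)^2},\qquad \frac12\int_{\R^4}|B_\ell|^2=2\pi^2 .
\end{equation}
We orient $\HH$ so that $B_\ell$ is self-dual. Extended trivially in the other variables, the instanton solves \eqref{YM} and is concentrated on a plane of dimension $1+n$. In String Theory, such solitons are regarded as thick $n$-branes \cite{To,St}, and a thin curved one is expected to sweep out an extremal surface. The problem is to prove that such solutions of \eqref{YM} exist, on a time interval independent of the thickness. The equations are energy-supercritical, the curvature has size $\ell^{-2}$, and the local theory only gives a time of order $\ell$.

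Let $\Sigma$ be a closed connected $n$-manifold and let
$$\Gamma=\{(t,X(t,\sigma)):\ t_-<t<t_+,\ \sigma\in\Sigma\},\qquad t_-<0<T<t_+,$$
where $X$ is a smooth family of embeddings of $\Sigma$ into $\R^N$. We assume that $\Gamma$ is a time-like extremal surface: the induced metric $\gamma_0$ is Lorentzian and the second fundamental form $\II$ is trace-free. We also assume that the normal bundle is trivial, which is automatic when $n\le2$ and $\Sigma$ is orientable. An orthonormal frame identifies the normal spaces with $\HH$, and the normal connection reads $dy+\theta y-y\theta'$, where $\theta,\theta'$ are $\im\HH$-valued $1$-forms on $\Gamma$. The size of the instanton will be governed by the linear wave equation
\begin{equation}\label{KG}
\gamma_0^{\alpha\beta}\nabla^\theta_\alpha\nabla^\theta_\beta\lambda+\tfrac14(\II^{\alpha\beta}\cdot\II_{\alpha\beta})\lambda=0,\qquad\lambda:\Gamma\to\HH,\quad\nabla^\theta\lambda=d\lambda+\theta\lambda .
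\end{equation}
The \emph{charge} of a solution is the flux of the conserved current $\im(\bar\lambda\nabla^\theta\lambda)$ through a time slice of $\Gamma$.

Our main result is the following.

\begin{theorem}\label{main}
{\rm(i)} Suppose that \eqref{KG} has a smooth solution $\lambda$ of zero charge which does not vanish on $\Gamma\cap\{0\le t\le T\}$. Then for every small $\ep>0$ there is a smooth solution $A_\ep$ of \eqref{YM} on $[0,T]\times\R^N$, with compactly supported curvature, such that
\begin{equation}\label{conv}
\Big|\iint\cT_\ep^{\mu\nu}\varphi_{\mu\nu}\,dx\,dt+2\pi^2\int_\Gamma\gamma_0^{\alpha\beta}\varphi_{\alpha\beta}\,d\mathrm{vol}_\Gamma\Big|\le C\ep|\log\ep|\,\|\varphi\|_{C^1}
\end{equation}
for every tensor field $\varphi$ compactly supported in $(0,T)\times\R^N$.

{\rm(ii)} If $n\le2$, such a solution $\lambda$ always exists. For any $n$, it exists if $T$ is small enough, depending only on $\Gamma$.
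\end{theorem}

Thus $\cT_\ep$ converges to the energy-momentum tensor of the Nambu--Goto brane $\Gamma$ with tension $2\pi^2$. The assumption that $\Gamma$ is extremal is necessary, since the limit must be divergence-free. We will show more precisely that, in a suitable gauge and normal frame, the curvature is within $O(\ep|\log\ep|)$ in $L^2$ of the instanton of size $\ep|\lambda|$ placed in each normal space. The time $T$ can be arbitrarily large: the string $X=\frac12(e^{i(\sigma+t)},e^{i(\sigma-t)},0)\in\R^5$, for instance, is smooth and embedded for all times. For $n\ge3$, we do not know whether (ii) holds for large $T$. We also prove, with no assumption on \eqref{KG}, that all smooth solutions which are initially concentrated on $\Gamma$ in a suitable sense remain so (Proposition \ref{prop:conc}).

Results of this type are known in codimensions one and two. Jerrard \cite{Je} treated semilinear wave equations, and Czubak and Jerrard \cite{CJ} the abelian Higgs model, by weighted energy estimates in normal coordinates. Del Pino, Jerrard and Musso \cite{dPJM} constructed interfaces with a precise profile. The slow motion of point-like monopoles was analysed by Stuart \cite{Stu}. In Riemannian geometry, the relation between Yang--Mills fields and minimal submanifolds of codimension four goes back to Tian \cite{Ti}. Brendle \cite{Bre} constructed concentrating solutions under nondegeneracy assumptions, and Badran \cite{Ba} recently did so for Yang--Mills--Higgs fields in codimension three. Our leading-order ansatz and equation \eqref{KG} are the Lorentzian versions of Brendle's ansatz and balancing condition. To our knowledge, Theorem \ref{main} is the first construction of solutions following general time-like extremal surfaces with $n\ge1$ in codimension larger than two.

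The proof is based on the idea used by Duan \cite{Du}, after Brenier \cite{Br}, for the extremal surfaces themselves. When the energy lacks the convexity one needs, one adds the conservation laws of the minors, and uses their differential constraints to reach a new symmetric hyperbolic form. Here the minors are the components of $\langle F\wedge F\rangle$. Combining them with the energy, as in Bogomolny's identity \cite{Bo}, gives a positive quadratic form for which the instanton is small. The corresponding symmetric system has bounded coefficients because $\Gamma$ is extremal, and it can be differentiated along $\Gamma$ any number of times, uniformly in $\ep$. For this reason we need neither a high-order expansion nor modulation equations. The data are prepared so that time derivatives are bounded, in the spirit of Kreiss \cite{Kr}. We achieve this by deforming the metric to a static one in the past, a device borrowed from \cite{FNW}.

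In the last section, we indicate what the same system gives for monopoles.

\section{Yang--Mills equations near an extremal surface}\label{sec:eq}

We denote by $z$ the points of $\Gamma$ and by $y\in\HH$ the normal vectors. From now on, $\alpha,\beta,\kappa$ refer to $z$ and $a,b$ refer to $y$. In the coordinates $(z,y)\mapsto z+y$, the metric is
\begin{equation}\label{metric}
g=\gamma_{\alpha\beta}(z,y)\,dz^\alpha dz^\beta+|dy+\theta y-y\theta'|^2,\qquad\gamma(z,0)=\gamma_0(z).
\end{equation}
Let $J=|\det\gamma|^{1/2}$ and $\rho=J(z,y)/J(z,0)$. If $\II_y$ is the shape operator in the direction $y$, then $\rho=\det(1-\II_y)=1-\frac12\tr\II_y^2+O(|y|^3)$. In particular,
\begin{equation}\label{extremal}
\nabla_y\rho(z,0)=0 ,
\end{equation}
and $\Delta_y\rho(z,0)=-\II^{\alpha\beta}\cdot\II_{\alpha\beta}$.

We need a time function which is constant on the normal fibres. Near $\Gamma$, the function $t'(z,y)=t(z)$ has a time-like differential, oriented like $dt$, and $t'-t=O(|y|)$. Take a cut-off $\psi(|y|)\in[0,1]$, equal to $1$ near $0$, with small support and with $\sup|r\psi'(r)|$ small. Then $s=t+\psi\,(t'-t)$ has a time-like differential. Given a small $\tau>0$, we may assume $|s-t|<\tau/2$, and we work on
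$$\mathcal M=\{-\tau\le s\le T+\tau\}.$$
We fix a small $r_0\le1/4$ such that $s=t'$ in a neighbourhood of the \emph{tube} $\{|y|\le3r_0\}$. In the tube we have the coordinates $(s,\sigma,y)$. We extend the field $\partial_s$ to $\mathcal M$ so that $ds(\partial_s)=1$ and $\partial_s=\partial_t$ outside a compact set. Its flow identifies $\mathcal M$ with $[-\tau,T+\tau]\times\R^N$.

Except in Proposition \ref{prop:conc}, Sections \ref{sec:eq}--\ref{sec:prop} use only the following facts: $g$ satisfies \eqref{metric} and \eqref{extremal} in the tube, $ds$ is time-like, and $g$ is the Minkowski metric outside a compact set.

Vectors tangent to the fibres are called vertical. Their orthogonal complement is spanned by the horizontal fields
$$H_\alpha=\partial_\alpha-(\theta_\alpha y-y\theta'_\alpha)\cdot\partial_y ,$$
whose flows map fibres isometrically to fibres. The bracket $\Omega_{\alpha\beta}=[H_\alpha,H_\beta]$ is vertical and linear in $y$. We split a $2$-form $F$ into forms of degree $2$, $1$ and $0$ on the fibres,
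$$B_{ab}=F(\partial_a,\partial_b),\qquad(e_\alpha)_a=F(H_\alpha,\partial_a),\qquad f_{\alpha\beta}=F(H_\alpha,H_\beta),$$
and we denote by $B^+$ and $B^-$ the self-dual and anti-self-dual parts of $B$. Let $\mathcal L_\alpha$ be the gauge-covariant Lie derivative along $H_\alpha$. On the fibres, let $d_y$ be the covariant exterior derivative, $d_y^\pm e=(d_ye)^\pm$, and let $\delta=-d_y^*$ be the covariant divergence, $(\delta B)_a=\nabla_bB_{ba}$.

The action is $\frac12\int(|B|^2+\langle e^\alpha,e_\alpha\rangle+\frac12\langle f^{\alpha\beta},f_{\alpha\beta}\rangle)J\,dz\,dy$, where indices are raised with $\gamma$. A variation of $A$ with vertical part $\xi$ and horizontal components $\phi_\alpha$ changes $B$, $e_\alpha$ and $f_{\alpha\beta}$ by $d_y\xi$, $\mathcal L_\alpha\xi-d_y\phi_\alpha$ and $\mathcal L_\alpha\phi_\beta-\mathcal L_\beta\phi_\alpha-\xi(\Omega_{\alpha\beta})$. Hence the Yang--Mills equations are
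\begin{align}
\delta B+J^{-1}\mathcal L_\alpha(Je^\alpha)+\iota_{\nabla_y\log\rho}B+\tfrac12f^{\alpha\beta}\Omega_{\alpha\beta}&=0,\tag{a}\\
J^{-1}\delta(Je^\alpha)-J^{-1}\mathcal L_\beta(Jf^{\beta\alpha})&=0,\tag{b}
\end{align}
where vertical vectors are identified with $1$-forms. The Bianchi identity reads
\begin{align}
\mathcal L_\alpha B-d_ye_\alpha&=0,\tag{c}\\
d_yB&=0,\tag{d}\\
\mathcal L_\alpha e_\beta-\mathcal L_\beta e_\alpha+d_yf_{\alpha\beta}-\iota_{\Omega_{\alpha\beta}}B&=0,\tag{e}\\
\textstyle\sum_{\rm cyclic}\big(\mathcal L_\alpha f_{\beta\kappa}+e_\alpha(\Omega_{\beta\kappa})\big)&=0.\tag{f}
\end{align}
Note that (d) is equivalent to $\delta B^+=\delta B^-$.

\section{Lifting of the system}\label{sec:lift}

\subsection{The minors of the curvature}

Let $E_0$ be the future unit normal to the slices $\{s=\text{const}\}$. It is horizontal in the tube. We measure tensors with the Riemannian metric $g+2E_0^\flat\otimes E_0^\flat$, so that the energy density is $h=\frac12|F|^2$. The Bianchi identity implies that the $4$-form $\frac12\langle F\wedge F\rangle$, whose components are the Pfaffian minors of $F$, is closed. Its vertical component is $M=\frac12(|B^+|^2-|B^-|^2)$, and $h=M$ for the instanton.

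Fix a cut-off $\zeta(|y|)\in[0,1]$, equal to $1$ for $|y|\le r_0$ and supported in $|y|<2r_0$. For $0<\ep\le1/2$, put
$$w=\zeta\sqrt{\ep^2+|y|^2}+1-\zeta\in[\ep,1],\qquad\tilde w=\sqrt{2-w^2}.$$
Let $\cW$ be the operator on $2$-forms which multiplies $B^+$ by $w$ and $B^-$ by $\tilde w$, and leaves $e$ and $f$ unchanged. Our new unknown is
$$U=\cW F=(U^+,U^-,e,f)=(wB^+,\tilde wB^-,e,f),$$
so that
$$\tfrac12|U|^2=h-(1-w^2)M.$$
We will also use the operator
$$\sP U=(wU^+,U^-,we,f),\qquad w|U|\le|\sP U|\le|U|.$$
Both $\cW$ and $\sP$ are the identity where $w=1$, and they extend as such to all of $\mathcal M$.

\subsection{The augmented system}

All vector fields below are smooth, independent of $\ep$, and constant outside a compact set. The letter $W$ denotes a vector field \emph{tangent to $\Gamma$}, that is, with vertical part $O(|y|)$. A coefficient is called \emph{uniform} if it is bounded independently of $\ep$, together with all its iterated derivatives along such fields. Examples are $w$, $\nabla w$ and $y/w$. The letter $c$ denotes uniform coefficients, which act only on tensor indices. We write $u*v$ for an expression which is bilinear in $u$ and $v$, formed with the Lie bracket and uniform coefficients.

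We fix a metric connection $\nabla'$ on $T\mathcal M$, trivial outside a compact set, for which $E_0$ is parallel. In the tube, we require that it preserves the splitting and equals the pulled-back normal connection on vertical vectors. Thus $\nabla'_VZ$ is the vertical part of $[V,Z]$ when $V$ is horizontal and $Z$ is vertical. Let $D$ be the covariant derivative given by $\nabla'$ and $A$.

We now regard $A$ and $F=\cW^{-1}U$ as independent, and define $\sL_AU$ as the list of the left-hand sides of (a)--(f), with three changes:
\begin{itemize}
\item in (a), $\delta B$ is replaced by $w^2\delta B^++(2-w^2)\delta B^-$;
\item (c) is multiplied by $\cW$;
\item (d) is multiplied by $w^2$.
\end{itemize}
The first change adds a multiple of the constraint (d). Where $w=1$, nothing is changed, and $\sL_AU$ consists, up to signs, of the components of the covariant divergence and exterior derivative of $F$. So $\sL_A=\sL^\mu D_\mu+\text{(terms of order zero)}$ is a linear operator defined on all of $\mathcal M$. If $A$ solves \eqref{YM} and $F_A$ is its curvature, then $\sL_A(\cW F_A)=0$.

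\begin{proposition}\label{prop:sym}
In the tube, complete $E_0$ to a local orthonormal horizontal frame $(E_\alpha)$. In this frame, up to terms of the form $cU$, the rows of $\sL_AU$ are
\begin{equation}\label{rows}
\begin{array}{ll@{\qquad}ll}
{\rm(a)}& w\,\delta U^++\tilde w\,\delta U^-+D^\alpha e_\alpha, &{\rm(b)}& \delta e_\alpha-D^\beta f_{\beta\alpha},\\[3pt]
{\rm(c^+)}& D_\alpha U^+-w\,d_y^+e_\alpha, &{\rm(c^-)}& D_\alpha U^--\tilde w\,d_y^-e_\alpha,\\[3pt]
{\rm(d)}& w\,d_yU^++w^2\tilde w^{-1}d_yU^-, &{\rm(e)}& D_\alpha e_\beta-D_\beta e_\alpha+d_yf_{\alpha\beta},\\[3pt]
{\rm(f)}& \sum_{\rm cyclic}D_\alpha f_{\beta\kappa}.
\end{array}
\end{equation}
On $\mathcal M$, the rows containing $D_{E_0}$ form, up to signs, an operator $\mathsf A^\mu D_\mu+c$. The matrices $\mathsf A^\mu$ are symmetric, they are bounded together with their first derivatives independently of $\ep$, and
\begin{equation}\label{speed}
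\big|\langle U,\mathsf A^\mu\xi_\mu U\rangle-\xi_0|U|^2\big|\le|\xi'|\,|U|^2
\end{equation}
for every covector $\xi$, where $\xi_0=\xi(E_0)$ and $\xi'$ is the spatial part of $\xi$.
\end{proposition}

\begin{proof}
Since $B^+=U^+/w$, we only have to look at the terms containing $B^+$. In (a) and (e), $B^+$ is contracted with $\nabla_y\log\rho$ and $\Omega_{\alpha\beta}$. Both fields vanish at $y=0$, the first by \eqref{extremal}, so these terms are of the form $cU$. Next, $w^2\nabla_aB^+=w\nabla_aU^+-(\partial_aw)U^+$. Finally, $\mathcal L_\alpha$ commutes with $\cW$, since $H_\alpha$ preserves $w$ and the metric of the fibres. The change of frame only produces bounded multiples of $e$ and $f$. This gives \eqref{rows}.

With $i,j=1,\dots,n$, the principal part of the evolution equations is
\begin{align*}
D_0e_0&=w\,\delta U^++\tilde w\,\delta U^-+D_ie_i, & D_0f_{0i}&=-\delta e_i+D_jf_{ji},\\
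D_0U^+&=w\,d_y^+e_0, & D_0e_i&=D_ie_0-d_yf_{0i},\\
D_0U^-&=\tilde w\,d_y^-e_0, & D_0f_{ij}&=D_if_{0j}-D_jf_{0i}.
\end{align*}
This system is symmetric, its coefficients depend only on $w$, and it is the Maxwell system where $w=1$. Its symbol satisfies
$$\langle U,\mathsf A^\mu\xi_\mu U\rangle=\xi_0|U|^2-2\langle\cW(\xi'\wedge\iota_{E_0}U),U'\rangle ,$$
where $U'$ is the spatial part of $U$. The self-dual and anti-self-dual parts of a decomposable $2$-form have the same norm. Hence $|\cW(\xi'\wedge\iota_{E_0}U)|=|\xi'\wedge\iota_{E_0}U|$, and \eqref{speed} follows from $|U|^2=|\iota_{E_0}U|^2+|U'|^2$.
\end{proof}

We call (b) and (c$^-$) the \emph{stiff} rows. Two properties can be read from \eqref{rows}.
\begin{itemize}
\item[(P1)] In the rows which are not stiff, the coefficients of the vertical derivatives have the form $c\,\sP$.
\item[(P2)] The stiff evolution equations are those of $f_{0i}$ and $U^-$. On these components, $\sP$ is the identity.
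\end{itemize}

\section{Properties of the augmented system}\label{sec:prop}

\subsection{Propagation of concentration}

Let $\cW_0$ be the operator $\cW$ for $\ep=0$. The form $\cW_0F$ is small in $L^2$ when $F$ is nearly vertical, nearly self-dual and concentrated near $\Gamma$.

\begin{proposition}\label{prop:conc}
There is a constant $C$ such that, for every smooth finite-energy solution of \eqref{YM} on the Minkowski slab $[0,T]\times\R^N$,
$$\mathcal E(t):=\int_{\R^N}|\cW_0F|^2(t,x)\,dx\le C\,\mathcal E(0),\qquad0\le t\le T.$$
If a sequence of such solutions has convergent total energies and $\mathcal E(0)\to0$, then $\cT^{\mu\nu}$ converges weakly to $-\Theta\,\gamma_0^{\mu\nu}d\mathrm{vol}_\Gamma$ for a constant $\Theta\ge0$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:sym}, the divergence of the current $\langle U,\mathsf A^\mu U\rangle$ is bounded by $C|U|^2$. By \eqref{speed}, its $t$-component is comparable to $|U|^2$, and its outward flux through backward light cones is nonnegative. We apply Gronwall's lemma in large cones and let $\ep\to0$.

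For a sequence as in the statement, $F-\zeta B^+\to0$ and $|y|\zeta B^+\to0$ in $L^2$. The energy-momentum tensor of a vertical self-dual form $B^+$ is $-\frac12|B^+|^2\gamma^{\mu\nu}$. So every weak limit of $\cT^{\mu\nu}$ has the form $-\gamma_0^{\mu\nu}m$, where $m$ is a measure on $\Gamma$. Since $\partial_\mu\cT^{\mu\nu}=0$, we have $\int\dv_\Gamma W\,dm=0$ for all compactly supported tangent fields $W$. Hence $m=\Theta\,d\mathrm{vol}_\Gamma$, and $\Theta$ is determined by the limit of the total energies.
\end{proof}

\subsection{Tangential derivatives}

Fix a finite family $\mathcal V$ of vector fields with the following properties. They are horizontal for $|y|\le r_0/4$. Their span contains the horizontal space at each point of the tube, and it is the whole tangent space outside $\{|y|<r_0/2\}$. For a word $I=V_1\cdots V_j$ in $\mathcal V$, we write $|I|=j$ and $D^I=D_{V_1}\cdots D_{V_j}$. We also fix a cut-off $\chi(|y|)$, equal to $1$ for $|y|\le r_0/8$ and supported in $|y|<r_0/4$.

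\begin{lemma}\label{lem:comm}
Suppose that $U-\cW F_A$ is a vertical $2$-form supported in $|y|<r_0/4$. Then
\begin{equation}\label{comm}
\sL_AD^IU=D^I\sL_AU+\Lambda_I+Q_I+Q_I',
\end{equation}
where, with coefficients independent of $A$ and $U$,
\begin{itemize}
\item $\Lambda_I$ is a sum of terms $cD^KU$ and $cD_WD^KU$ with $|K|<|I|$;
\item $Q_I$ is a sum of terms $\sP D^KU*D^{K'}U$ with $|K|+|K'|<|I|$;
\item $Q'_I$ is a sum of terms $D^KU*D^{K'}U$ with $|K|+|K'|<|I|$, which lie in the stiff rows and are supported in $|y|<r_0/4$.
\end{itemize}
\end{lemma}

\begin{proof}
For $V\in\mathcal V$, $W$ tangent to $\Gamma$, and $Z$ arbitrary, we have
\begin{equation}\label{curv}
F_A(V,Z)=cU,\qquad F_A(V,W)=c\,\sP U .
\end{equation}
Indeed, where $V$ is horizontal, the first quantity involves only $e$ and $f$, and the second only $ye$ and $f$. Elsewhere $w$ is bounded below.

Where $V$ is horizontal, $\nabla'_V\sL^\mu=0$ by \eqref{rows}. Thus, in the frame $(E_\mu)=(E_\alpha,\partial_a)$,
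$$[D_V,\sL_A]u=\sL^\mu D_{[V,E_\mu]-\nabla'_VE_\mu}u+\sL^\mu[F_A(V,E_\mu),u]+cu .$$
The field $[V,E_\mu]-\nabla'_VE_\mu$ is tangent to $\Gamma$: this is clear for $E_\alpha$, and for $\partial_a$ it is horizontal by the choice of $\nabla'$. By \eqref{curv}, the curvature terms with $E_\mu$ horizontal have the form $\sP U*u$. By (P1), those with $E_\mu$ vertical have the form $U*\sP u$, except in the stiff rows, where they have the form $U*u$.

On the support of $1-\chi$, the operator $\sP^{-1}$ is uniform and the tangency condition is empty. Splitting the commutator with $\chi$, we therefore obtain on all of $\mathcal M$ terms of the types just listed, the terms $U*u$ being supported in $|y|<r_0/4$. The lemma follows by induction on $|I|$, using
$$D_VD_Wu=D_WD_Vu+D_{[V,W]}u+\sP U*u+cu,\qquad D_V\sP u=\sP D_Vu+c\,\sP u,$$
and the fact that $D_V$ preserves the stiff rows in the tube.
\end{proof}

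\subsection{Estimates on the fibres}

On a slice $\{s=\text{const}\}$, let ``ext'' denote the complement of $\{|y|<r_0\}$. We use the norms
\begin{align*}
\|u\|_p&=\|u\|_{L^2_\sigma L^p_y(|y|<r_0)}+\|u\|_{L^2(\rm ext)},\\
\|u\|_{p,\infty}&=\|u\|_{L^\infty_\sigma L^p_y(|y|<r_0)}+\|u\|_{L^\infty(\rm ext)} .
\end{align*}
H\"older's inequality gives
\begin{equation}\label{holder}
\int|u||v|\le C\|u\|_4\|v\|_{4/3},\qquad\|uv\|_p\le\|u\|_{p_1}\|v\|_{p_2,\infty},\quad\frac1p=\frac1{p_1}+\frac1{p_2}.
\end{equation}
Moreover,
\begin{equation}\label{sob}
\|u\|_{4,\infty}\le C\sum_{|I|\le N}\|D^Iu\|_4,
\end{equation}
with $C$ independent of $A$. Indeed, horizontal flows preserve the balls $|y|<r_0$. So by Kato's inequality, the gradient of $\sigma\mapsto\|u\|_{L^4_y}$ is bounded by $C\sum_V\|D_Vu\|_{L^4_y}$, and we can iterate the first-order Sobolev inequalities on $\Sigma$. In the exterior region we do the same with $|u|$.

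\begin{lemma}\label{lem:ell}
Suppose that $\|\cW F_A\|_{4,\infty}\le C_0$ on a slice. Let $G$ be a $2$-form with $\sL_AG=R+R'$, where $R'$ lies in the stiff rows. Then, on this slice,
$$\|\sP G\|_4+\|wDG\|_2\le C\Big(\|G\|_2+\sum_{V\in\mathcal V}\|D_VG\|_2+\|R\|_2+\|wR'\|_2\Big),$$
where $C$ is independent of $\ep$ and depends on $A$ only through $C_0$.
\end{lemma}

\begin{proof}
The horizontal derivatives and the exterior region are controlled by the right-hand side. Fix a fibre, and let $\phi$ be one of the components of $\zeta\sP G$. It is a compactly supported form of degree $0$, $1$ or $2$ on $\R^4$. We claim that
$$|d_y\phi|+|\delta\phi|\le C\Big(|G|+\sum_V|D_VG|+|R|+w|R'|\Big).$$
Write $G=(G^+,G^-,e,f)$. Up to the Hodge star, row (d) of \eqref{rows} is $w\,\delta G^+-w^2\tilde w^{-1}\delta G^-$. Together with (a), it controls $\delta G^-$ and $w\,\delta G^+$, hence also $d_yG^-$ and $w\,d_yG^+$. Row (e) controls $d_yf$. Row (c$^+$) and $w$ times the stiff rows control $w\,d_ye_\alpha$ and $w\,\delta e_\alpha$. Since $\nabla w$ is bounded, the claim follows.

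Let $B$ be the vertical part of $F_A$. The Weitzenb\"ock formula on $\R^4$ gives
$$\int|\nabla_y\phi|^2\le\int|d_y\phi|^2+|\delta\phi|^2+C|B||\phi|^2 .$$
The last term is absent in degree $0$, and involves only $B^-$ when $\phi$ is anti-self-dual \cite{BL}. In the other cases $|\phi|\le w|G|$, and $w|B|\le|\cW F_A|$. So in all cases the curvature term is at most
$$C\int|\cW F_A|\,|G|\,|\phi|\le CC_0\|G\|_{L^2_y}\|\phi\|_{L^4_y}.$$
It can be absorbed, since $\|\phi\|_{L^4_y}\le C\|\nabla_y\phi\|_{L^2_y}$. We conclude by integrating over $\Sigma$.
\end{proof}

\section{Construction of the solutions}

We now prove part (i) of Theorem \ref{main}. Part (ii) is proved in Appendix B.

\subsection{A static past}

Choose $\tau$ so small that $\lambda\neq0$ on $\Gamma\cap\mathcal M$. Equation \eqref{KG} and the charge are invariant under the change of normal frame $y\to uy$, $\lambda\to u\lambda$, $|u|=1$. So we may assume that $\lambda$ is real and positive. With $q=\theta+d\log\lambda$, equation \eqref{KG} becomes
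\begin{equation}\label{riccati}
\dv_{\gamma_0}q+\gamma_0^{\alpha\beta}q_\alpha q_\beta=\tfrac14\Delta_y\rho(z,0).
\end{equation}
Its imaginary part says that the $n$-form $\star(\lambda^2\theta)$ is closed, where $\star$ is the Hodge operator of $\gamma_0$.

\begin{lemma}\label{lem:past}
One can modify $g,\gamma,\theta,\theta'$ and $\lambda>0$ in $\{s\le-\tau/2\}$ so that the properties of $g$ listed in Section \ref{sec:eq} and equation \eqref{riccati} still hold, and so that, near $s=-\tau$,
$$g=-ds^2+g_*,\qquad\gamma=-ds^2+\gamma_*(\sigma),\qquad\theta=\theta'=0,\qquad\lambda=1,$$
with Riemannian metrics $g_*$ and $\gamma_*$ independent of $s$.
\end{lemma}

\begin{proof}
The Lorentzian metrics for which $ds$ is time-like form a convex set when they are described by their lapse, shift and spatial metric. So we can interpolate $\gamma$ to the required value, and we do the same with $\theta'$ and $\lambda$. Since the charge vanishes, $\star(\lambda^2\theta)=d\beta$ for an $(n-1)$-form $\beta$. We cut off $\beta$ near $s=-\tau$, and define the new $\theta$ by the same formula, with the new $\beta$, $\gamma_0$ and $\lambda$. Then the imaginary part of \eqref{riccati} holds.

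Next we multiply $\gamma$ by $\exp(p(z)\cdot y+b(z)|y|^2)$, which does not change $\gamma_0$. There is a unique choice of $p$, and then of $b$, for which \eqref{extremal} and the real part of \eqref{riccati} hold. Both vanish for $s\ge-\tau/2$ and near $s=-\tau$. Formula \eqref{metric} now defines $g$ in a neighbourhood of the tube. Away from the tube we interpolate $g$ to a product metric, and we patch the two definitions with a cut-off in $|y|$, again by convexity.
\end{proof}

We now work with the modified metric. It is the Minkowski metric on $\{0\le t\le T\}$.

\subsection{An approximate solution of the augmented system}

Let $\ell=\ep\lambda(z)$, and define in the tube
$$\hat A=\frac{\im(\bar y\,dy)+\chi^2\ell^2\theta'}{\chi^2\ell^2+|y|^2}.$$
Where $\chi=0$, this is $u^{-1}du$ with $u=y/|y|$. So $\hat A$ extends as a flat connection outside the tube. The resulting bundle is trivial, since $\mathcal M$ is contractible. After the gauge transformation by $u$, we have $\hat A=O(\ep^2)$ in every $C^m$ norm on $|y|\ge r_0/16$. Where $\chi=1$, the curvature is
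$$\hat F=\frac{\ell^2\,\bar\omega\wedge\omega}{(\ell^2+|y|^2)^2}+\frac{\ell^2(d\theta'+\theta'\wedge\theta')}{\ell^2+|y|^2},\qquad\omega=dy-y\theta'-y\,d\log\lambda .$$

We write $\cO_j$ for a quantity supported in $|y|\le r_0/4$ which is bounded by $C\ep^2w^{-j}$, together with all its derivatives along $\partial_z$ and $w\partial_y$. Let $\hat D$ be the derivative $D$ for the connection $\hat A$. Then $\hat D_W$ preserves $\cO_j$, and $\hat D$ maps $\cO_j$ to $\cO_{j+1}$. Put $Y_\alpha=q_\alpha y$. Since $\omega(H_\alpha)=-Y_\alpha$, the components of $\hat F$ where $\chi=1$ are
$$\hat B=B_\ell=\cO_4,\qquad\hat e_\alpha=-\iota_{Y_\alpha}B_\ell=\cO_3,\qquad\hat f=\cO_2 .$$

Since the connection and the $2$-form are independent in the augmented system, we may correct the second without changing the first. Let $S(z)$ be the trace-free part of $\nabla_y^2\rho(z,0)$, and write $(S\cdot B)_{ab}=S_{aa'}B_{a'b}+S_{bb'}B_{ab'}$. We set
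$$\mu=\chi\Big(\tfrac18(\ell^2+|y|^2)\,S\cdot B_\ell-\tfrac12\gamma_0^{\alpha\beta}\big(Y_\alpha\wedge\iota_{Y_\beta}B_\ell\big)^-\Big),\qquad\hat U=\cW(\hat F+\mu).$$
The form $\mu=\cO_2$ is vertical and, by Appendix A, anti-self-dual.

\begin{lemma}\label{lem:app}
We have $\hat U=\cO_3$ and $\sP\hat U=\cO_2$. The stiff rows of $\sL_{\hat A}\hat U$ are $\cO_3$, and the other rows are $\cO_2$.
\end{lemma}

\begin{proof}
The first statement is clear, and it is enough to prove the second where $\chi=1$. Rows (c)--(f) vanish for $\hat F$ by the Bianchi identity, and $\mu$ contributes $\cO_2$ to them. Row (b) is $\cO_3$, because $\delta\hat e_\alpha=0$ by \eqref{A1}.

Since $\delta B_\ell=0$, row (a) equals
\begin{equation}\label{rowa}
2\delta\mu+J_0^{-1}\mathcal L_\alpha\big(J_0\gamma_0^{\alpha\beta}\hat e_\beta\big)+\iota_{\nabla_y^2\rho(z,0)y}B_\ell+\cO_2,\qquad J_0=J(z,0).
\end{equation}
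By (c), $\mathcal L_\alpha B_\ell=-d_y\iota_{Y_\alpha}B_\ell$. Moreover, $[H_\alpha,Y_\beta]=(\partial_\alpha q_\beta+[\theta_\alpha,q_\beta])y$ and $\gamma_0^{\alpha\beta}[\theta_\alpha,q_\beta]=0$. So the second term of \eqref{rowa} is
$$-\iota_{(\dv q)y}B_\ell+\gamma_0^{\alpha\beta}\iota_{Y_\beta}d_y\iota_{Y_\alpha}B_\ell .$$
We apply \eqref{A2} in a frame which diagonalizes $\gamma_0$, and then use \eqref{riccati}. This expression becomes
$$\gamma_0^{\alpha\beta}\delta\big(Y_\alpha\wedge\iota_{Y_\beta}B_\ell\big)^--\tfrac14\Delta_y\rho(z,0)\,\iota_yB_\ell .$$
Therefore \eqref{rowa} equals $\frac14\delta\big((\ell^2+|y|^2)S\cdot B_\ell\big)+\iota_{Sy}B_\ell+\cO_2$, which is $\cO_2$ by \eqref{A3}.
\end{proof}

Put $\eta=\ep^2|\log\ep|$. Direct integration in $\R^4$ gives
\begin{equation}\label{sizes}
\begin{gathered}
\|\cO_3\|_{4,\infty}+\sup|\cO_2|\le C,\qquad\|\cO_3\|_{2,\infty}+\|\cO_2\|_{4,\infty}\le C\ep,\\
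\|\cO_3\|_{4/3}+\|\cO_2\|_2\le C\eta .
\end{gathered}
\end{equation}

\subsection{The equations for the differences}

Let $A$ be the solution of the Yang--Mills equations with the Cauchy data of $\hat A$ at $s=-\tau$. The electric field of these data vanishes, so the constraint holds. The solution exists and is smooth for a short time (see Appendix C). We choose the gauge in which $a=A-\hat A$ satisfies
$$a(\partial_s)=0,\qquad a|_{s=-\tau}=0 .$$
Let $F$ be the curvature of $A$, let $U=\cW F$, and put
$$G_I=D^IU-\hat D^I\hat U .$$
These forms have compact support, and
\begin{equation}\label{shift}
D_VG_I=G_{VI}-[a(V),\hat D^I\hat U].
\end{equation}
We fix $k=2N+4$ and define, on each slice,
\begin{gather*}
\sE_j=\sum_{|I|\le j}\|G_I\|_2,\qquad\sN_j=\sum_{|I|\le j}\big(\|\sP G_I\|_4+\|wDG_I\|_2\big),\qquad\sE_{-1}=\sN_{-1}=0,\\
\sa=\eta+\sum_{W,Z}\big(\|a(Z)\|_2+\|a(W)\|_4+\|\hat D_W(a(Z))\|_2\big).
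\end{gather*}
Here $Z$ and $W$ run through finite families of fields commuting with $\partial_s$, which generate, over smooth functions, all vector fields and all fields tangent to $\Gamma$ respectively.

At $s=-\tau$, we have $\sE_k+\sN_{k-1}+\sa\le C\eta$. Indeed, near the part $|y|<r_0/8$ of this slice, $\hat A$ is an exact static solution and $\mu=0$. So $A=\hat A$ there, by finite speed of propagation. On the rest of the slice the data are $O(\ep^2)$ in every $C^m$ norm, and the equations give the same bound for all time derivatives of $F$.

We make the bootstrap assumption
\begin{equation}\label{boot}
\sE_k+\sN_{k-1}\le\ep\qquad\text{on }[-\tau,s_*).
\end{equation}
All constants below are independent of $\ep$ and $s_*$. By \eqref{sob}, \eqref{sizes} and $w\ge\ep$,
\begin{equation}\label{low}
\|\sP D^IU\|_{4,\infty}\le C\ep,\qquad\|D^IU\|_{4,\infty}\le C,\qquad|I|\le k/2.
\end{equation}
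The same bounds hold for $\hat D^I\hat U$, for every $I$.

\begin{lemma}\label{lem:a}
We have $\|a\|_{4,\infty}\le C$ and $\displaystyle\sa(s)\le C\eta+C\int_{-\tau}^s(\sE_1+\sN_0+\sa)$.
\end{lemma}

\begin{proof}
Let $\Phi=F-\hat F=\cW^{-1}G_\emptyset+\mu$. The gauge condition gives
\begin{align*}
\hat D_s(a(Z))&=\Phi(\partial_s,Z),\\
\hat D_s\hat D_W(a(Z))&=\hat D_W(\Phi(\partial_s,Z))+[\hat F(\partial_s,W),a(Z)].
\end{align*}
Since $\partial_s$ is tangent to $\Gamma$, we have
$$\Phi(\partial_s,Z)=cG_\emptyset+\cO_1,\qquad\Phi(\partial_s,W)=c\,\sP G_\emptyset+\cO_0,\qquad|\hat F(\partial_s,W)|\le C .$$
By \eqref{low}, $\|G_\emptyset\|_{4,\infty}\le C$. We also have $\hat D_WG_\emptyset=D_WG_\emptyset-[a(W),G_\emptyset]$, and
\begin{equation}\label{DW}
|D_Wu|\le C\Big(\sum_V|D_Vu|+w|Du|\Big).
\end{equation}
With \eqref{shift} and \eqref{holder}, this gives $\|\hat D_WG_\emptyset\|_2\le C(\sE_1+\sN_0+\sa)$. Both claims follow by integration in $s$.
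\end{proof}

\begin{lemma}\label{lem:R}
For $|I|=j\le k$, we have $\sL_AG_I=R_I+R_I'$, where $R'_I$ lies in the stiff rows and is supported in $|y|<r_0/4$, and
\begin{align}
\|R_I\|_2+\|wR'_I\|_2&\le C(\sE_j+\sN_{j-1}+\sa),\label{R1}\\
\|R'_I\|_{4/3}&\le C(\sE_{j-1}+\sa),\label{R2}\\
\|D_VR'_I\|_{4/3}&\le C(\sE_j+\sa),\qquad V\in\mathcal V.\label{R3}
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{lem:comm} applies to both $(A,U)$ and $(\hat A,\hat U)$, and $\sL_AU=0$. Subtracting the two identities, we get
$$\sL_AG_I=-\hat D^I\sL_{\hat A}\hat U-\sL^\mu[a(E_\mu),\hat D^I\hat U]+(\Lambda_I-\hat\Lambda_I)+(Q_I-\hat Q_I)+(Q'_I-\hat Q'_I).$$
We let $R_I'$ be $Q'_I-\hat Q'_I$ plus $\chi$ times the stiff rows of the first two terms, and $R_I$ the rest. We treat the five terms in turn, using \eqref{holder}, \eqref{sizes} and \eqref{low}.

\emph{The residual.} By Lemma \ref{lem:app}, it contributes $\cO_2$ to $R_I$ and $\cO_3$ to $R_I'$. Since $D_V\cO_3=\cO_3+[a(V),\cO_3]$, its contribution to each of the three bounds is at most $C\sa$.

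\emph{The term containing $a$.} By (P1), its contribution to $R_I$ is a sum of terms $a*\cO_2$ and $a(W)*\cO_3$. Their $L^2$ norms are at most $C\|a\|_2$ and $C\|a(W)\|_4$. Its contribution to $R'_I$ has the form $a*\cO_3$, and
$$\|w\,a*\cO_3\|_2+\|a*\cO_3\|_{4/3}\le C\|a\|_2 .$$
Finally, $D_V(a*\cO_3)=\hat D_Va*\cO_3+a*\cO_3+[a(V),a*\cO_3]$, so that
$$\|D_V(a*\cO_3)\|_{4/3}\le C\big(\|\hat D_Va\|_2+\|a\|_2+\|a(V)\|_4\|a\|_{4,\infty}\big)\le C\sa .$$

\emph{The term $\Lambda_I-\hat\Lambda_I$.} It is a sum of terms $cG_K$, $cD_WG_K$ and $a(W)*\cO_3$, with $|K|<j$. By \eqref{DW} and \eqref{shift}, it satisfies \eqref{R1}.

\emph{The term $Q_I-\hat Q_I$.} We write each difference of products as
\begin{equation}\label{diff}
u*v-\hat u*\hat v=(u-\hat u)*v+\hat u*(v-\hat v),
\end{equation}
where $v$ is the factor with fewer derivatives. Then \eqref{low} applies to both $v$ and $\hat u$. In each resulting product, one of the two factors carries $\sP$. If it is the difference, the $L^2$ norm is at most $C\|\sP G_K\|_4$. Otherwise, it is at most $C\ep\|G_K\|_4\le C\|\sP G_K\|_4$. Since $|K|<j$, we get the bound $C\sN_{j-1}$.

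\emph{The term $Q'_I-\hat Q'_I$.} Since $w|u|\le|\sP u|$, the previous argument gives \eqref{R1}. By \eqref{diff}, the norm $\|\cdot\|_{4/3}$ of this term is at most $C\sum_{|K|<j}\|G_K\|_2$, which gives \eqref{R2}. For \eqref{R3}, we write
$$D_V(Q'_I-\hat Q'_I)=(D_VQ'_I-\hat D_V\hat Q'_I)-[a(V),\hat Q'_I].$$
The first part is a sum of differences \eqref{diff} with at most $j$ derivatives in total, so it is bounded by $C\sE_j$. The second is bounded by $C\|a(V)\|_4\|\cO_3\|_{4,\infty}^2\le C\sa$.
\end{proof}

\subsection{End of the proof}

By \eqref{low}, we may apply Lemma \ref{lem:ell} to $G_I$. With \eqref{shift} and \eqref{R1}, it gives $\sN_j\le C(\sE_{j+1}+\sN_{j-1}+\sa)$ for $j\le k-1$. By induction,
\begin{equation}\label{NX}
\sN_{k-1}\le C\sX,\qquad\sX:=\sE_k+\sa .
\end{equation}

The energy identity for the symmetric system of Proposition \ref{prop:sym}, together with \eqref{R1} and (P2), gives for $|I|\le k$
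\begin{equation}\label{energy}
\|G_I(s)\|_2^2\le C\eta^2+C\int_{-\tau}^s\sX^2+C\Big|\int_{-\tau}^s\!\int\langle\sP G_I,cR_I'\rangle\Big|.
\end{equation}
If $|I|\le k-1$, the inner integral is at most $C\|\sP G_I\|_4\|R_I'\|_{4/3}\le C\sX^2$. With Lemma \ref{lem:a}, we obtain
\begin{equation}\label{lower}
(\sE_{k-1}+\sa)^2(s)\le C\eta^2+C\int_{-\tau}^s\sX^2 .
\end{equation}

If $|I|=k$, write $I=VK$. On the support of $R_I'$, the field $V$ is horizontal, so \eqref{shift} gives
$$\sP G_I=D_V\sP G_K+[a(V),\cO_2].$$
The second term contributes at most $C\int\|a(V)\|_4\|R'_I\|_{4/3}\le C\int\sX^2$ to \eqref{energy}. In the first, we integrate by parts along $V$. By \eqref{R2} and \eqref{R3}, the interior terms are at most
$$C\int_{-\tau}^s\|\sP G_K\|_4\big(\|R'_I\|_{4/3}+\|D_VR'_I\|_{4/3}\big)\le C\int_{-\tau}^s\sX^2,$$
and the boundary terms are at most $C\eta^2+C\sX(s)\,(\sE_{k-1}+\sa)(s)$. By Young's inequality and \eqref{lower},
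$$\sX^2(s)\le C\eta^2+C\int_{-\tau}^s\sX^2 .$$
Gronwall's lemma and \eqref{NX} now give
$$\sE_k+\sN_{k-1}\le C\ep^2|\log\ep|\qquad\text{on }[-\tau,s_*).$$

For small $\ep$, this improves \eqref{boot}. So \eqref{boot} and \eqref{low} hold as long as the solution is smooth. By Appendix C, the solution then extends smoothly to all of $\mathcal M$. Its restriction to $\{0\le t\le T\}$ is a solution $A_\ep$ of \eqref{YM} in the Minkowski space.

Let $B_*$ be the vertical form equal to $B_\ell$ for $|y|<r_0$ and to $0$ elsewhere. On every slice,
$$\|F-B_*\|_2\le\ep^{-1}\|G_\emptyset\|_2+\|\mu\|_2+\|\hat F-B_*\|_2\le C\ep|\log\ep| .$$
Hence $\cT_\ep^{\mu\nu}$ differs by $O(\ep|\log\ep|)$ in $L^1$ from the energy-momentum tensor of $B_*$, which is $-\frac12|B_*|^2\gamma^{\mu\nu}$. Since $\frac12\int|B_\ell|^2dy=2\pi^2$ and $\int|y||B_\ell|^2dy\le C\ep$, we obtain \eqref{conv}. \qed

\section{Toward monopoles in codimension three}

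The Yang--Mills--Higgs equations without potential, for a pair $(A,\Psi)$ on $\R^{1+n+3}$, are the equations \eqref{YM} for a connection $A+\Psi\,dy_0$ which does not depend on an additional variable $y_0$. The equation $B^-=0$ is then Bogomolny's equation for monopoles. Let $\Gamma\subset\R^{1+n+3}$ be a time-like extremal surface as in the introduction, now of codimension three. The computations of Sections \ref{sec:eq} and \ref{sec:lift} apply with $w$ a function of the distance to $\Gamma$ in $\R^{1+n+3}$, because $\nabla_y\log\rho$ and $\Omega_{\alpha\beta}$ are bounded by a multiple of this distance. So Proposition \ref{prop:conc} holds for monopoles, with the same proof and with integrals over $\R^{n+3}$.

We do not prove the analogue of Theorem \ref{main} in this case. The field of a monopole decays only like $|y|^{-2}$, and the approximate solution would have to include the radiation emitted by the brane.

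\appendix

\section{Identities for the instanton}

Let $B=B_\ell$, let $Y=qy$ with $q\in\HH$, and let $S$ be a trace-free symmetric matrix. We prove that $S\cdot B$ is anti-self-dual and that, for the instanton connection,
\begin{align}
\delta\iota_YB&=0,\label{A1}\\
\iota_Yd_y\iota_YB&=\delta(Y\wedge\iota_YB)^--\iota_{q^2y}B,\label{A2}\\
\delta\big((\ell^2+|y|^2)\,S\cdot B\big)&=-4\,\iota_{Sy}B.\label{A3}
\end{align}
Let $(u_a)$ be an orthonormal basis of $\HH$ with $Su_a=s_au_a$, and let $\phi=(\ell^2+|y|^2)^{-1}$. Then $B(u,v)=2\ell^2\phi^2\im(\bar uv)$ and $\delta B=0$. Since $B$ is self-dual,
\begin{equation}\label{A4}
(v\wedge\iota_vB)^+=\tfrac12|v|^2B\qquad\text{for every vector }v.
\end{equation}
As $S\cdot B=\sum s_a\,u_a\wedge\iota_{u_a}B$ and $\sum s_a=0$, the form $S\cdot B$ is anti-self-dual.

Let $\xi=\iota_YB$. Then $\delta\xi=\sum_bB(qu_b,u_b)$. This vanishes because $\sum_b\bar u_b\bar qu_b=4\re q$ is real, which proves \eqref{A1}.

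Since $\xi(Y)=0$, we have $(\iota_Yd_y\xi)_a=\nabla_Y\xi_a+\xi_b\partial_aY_b$. By \eqref{A1},
$$\delta(Y\wedge\xi)_a=(\dv Y)\xi_a+\nabla_Y\xi_a-\xi_b\partial_bY_a .$$
Since $\partial_aY_b+\partial_bY_a=2(\re q)\delta_{ab}$, it follows that $\iota_Yd_y\xi=\delta(Y\wedge\xi)-2(\re q)\xi$. By \eqref{A4}, $\delta(Y\wedge\xi)^+=|q|^2\iota_yB$. Now \eqref{A2} follows from $q^2=2(\re q)q-|q|^2$.

For $a\ne b$, we have $(\ell^2+|y|^2)(S\cdot B)_{ba}=2\ell^2(s_a+s_b)\phi\,\bar u_bu_a$, and
$$\nabla_b(\phi\,\bar u_bu_a)=\phi^2\sum_my_m\big(-2\delta_{bm}\bar u_bu_a+[\bar u_mu_b,\bar u_bu_a]\big).$$
The bracket equals $2\bar u_mu_a$ if $a,b,m$ are distinct, and $0$ otherwise. Multiply by $s_a+s_b$ and sum over $b\ne a$. For $m\ne a$, the coefficient of $\phi^2y_m\bar u_mu_a$ is
$$-2(s_a+s_m)+2\sum_{b\ne a,m}(s_a+s_b)=-4s_m .$$
This proves \eqref{A3}.

\section{Proof of Theorem \ref{main} (ii)}

Let $\nu$ be the future unit normal in $\Gamma$ to the time slices. Let $\lambda_*$ be the solution of \eqref{KG} with $\lambda_*=1$ and $\nabla^\theta_\nu\lambda_*=0$ at $t=0$. It has zero charge and does not vanish for small times. This proves the second statement.

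Now let $n\le2$ and $\Gamma_T=\Gamma\cap\{0\le t\le T\}$. The smooth solutions of \eqref{KG} form a right $\HH$-module. The form
$$b(\lambda,\lambda')=\int_{\Gamma\cap\{t=\text{const}\}}\bar\lambda\,\nabla^\theta_\nu\lambda'-\overline{\nabla^\theta_\nu\lambda}\,\lambda'$$
does not depend on the slice. The charge is $\mathcal Q(\lambda)=\frac12b(\lambda,\lambda)$, and $d\mathcal Q_\lambda(\lambda')=\im b(\lambda,\lambda')$.

For each $z\in\Gamma_T$, the right $\HH$-linear map $\lambda'\mapsto(\lambda'(z),b(\lambda_*,\lambda'))\in\HH^2$ is onto. To see this, prescribe Cauchy data on the slice through $z$. The value $\lambda'(z)$ is arbitrary. The data of $\lambda_*$ on this slice are nonzero at some point other than $z$, so there are also data vanishing near $z$ with $b(\lambda_*,\lambda')\neq0$.

By compactness, there is a finite-dimensional real space of solutions $\mathcal S\ni\lambda_*$ such that $\lambda'\mapsto(\lambda'(z),b(\lambda,\lambda'))$ maps $\mathcal S$ onto $\HH^2$, for all $z$ in a neighbourhood $\Gamma'$ of $\Gamma_T$ and all $\lambda\in\mathcal S$ near $\lambda_*$. Thus, near $\lambda_*$, the set $\mathcal Z=\{\lambda\in\mathcal S:\mathcal Q(\lambda)=0\}$ is a manifold, and $(z,\lambda)\mapsto\lambda(z)$ is a submersion from $\Gamma'\times\mathcal Z$ to $\HH$. Its zero set has dimension $\dim\mathcal Z+(n+1)-4<\dim\mathcal Z$. So the projection of this set to $\mathcal Z$ has measure zero, and almost every $\lambda\in\mathcal Z$ near $\lambda_*$ has no zero on $\Gamma_T$. \qed

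\section{Continuation of smooth solutions}

In a Lorenz gauge, the Yang--Mills equations are a semilinear system of wave equations. So smooth data satisfying the constraint have a local smooth solution, unique up to gauge, with finite speed of propagation. Suppose that our solution is smooth and satisfies \eqref{low} on $[-\tau,s_*)$. We show that it extends smoothly to $s_*$, and hence beyond. In this appendix $\ep$ is fixed, and the constants may depend on it.

We first show that $F$ is bounded. In the exterior region this is part of \eqref{low}. The curvature satisfies $D^\mu D_\mu F=F*F+cDF+cF$. So on each fibre,
$$|\nabla_a\nabla_aF|\le C\big(|F|^2+|\nabla_yF|+\Xi\big),\qquad\Xi=\sum_{|I|\le2}|D^IF| .$$
By \eqref{low}, $\Xi$ is bounded in $L^4(|y|<2r_0)$, uniformly in the fibre. The function $v=1+|F|^2$ is therefore bounded in $L^2(|y|<2r_0)$, and
$$-\Delta_yv\le2|F||\nabla_a\nabla_aF|-2|\nabla_yF|^2\le C(1+\Xi)\,v .$$
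In dimension four, nonnegative subsolutions with a potential in $L^p$, $p>2$, are locally bounded in terms of their $L^2$ norm and the norm of the potential \cite[Theorem 4.1]{HL}. Hence $|F|\le C$.

Next we commute $m$ spatial covariant derivatives with the usual symmetric hyperbolic Maxwell system for $F$. The commutators are linear terms of order at most $m$ and terms $\nabla^iF*\nabla^jF$ with $i+j<m$. The interpolation inequality
$$\|\nabla^iF\|_{L^{2l/i}}\le C\|F\|_{L^\infty}^{1-i/l}\|\nabla^lF\|_{L^2}^{i/l},\qquad0<i<l,$$
is proved by integration by parts and holds with $C$ independent of the connection \cite[Section 12]{Ha}. It gives $\|\nabla^iF*\nabla^jF\|_{L^2}\le C\|\nabla^{i+j}F\|_{L^2}$. By Gronwall's lemma and the Sobolev inequality, all covariant derivatives of $F$ stay bounded on $[-\tau,s_*)$. The equation $\hat D_s(a(Z))=(F-\hat F)(\partial_s,Z)$ then bounds all derivatives of $a$, by induction on their order. So $A$ extends smoothly to $s_*$.

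\begin{thebibliography}{99}
\bibitem{At} M. F. Atiyah, {\it Geometry of Yang--Mills fields,} Scuola Normale Superiore, Pisa, 1979.
\bibitem{Ba} M. Badran, {\it Nonabelian Higgs fields from minimal submanifolds,} arXiv:2610.35837.
\bibitem{BPST} A. A. Belavin, A. M. Polyakov, A. S. Schwartz, Yu. S. Tyupkin, {\it Pseudoparticle solutions of the Yang--Mills equations,} Phys. Lett. B 59 (1975) 85--87.
\bibitem{Bo} E. B. Bogomolny, {\it The stability of classical solutions,} Sov. J. Nucl. Phys. 24 (1976) 449--454.
\bibitem{BL} J.-P. Bourguignon, H. B. Lawson, {\it Stability and isolation phenomena for Yang--Mills fields,} Comm. Math. Phys. 79 (1981) 189--230.
\bibitem{Bre} S. Brendle, {\it On the construction of solutions to the Yang--Mills equations in higher dimensions,} arXiv preprint, 2003.
\bibitem{Br} Y. Brenier, {\it Hydrodynamic structure of the augmented Born--Infeld equations,} Arch. Ration. Mech. Anal. 172 (2004) 65--91.
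\bibitem{CJ} M. Czubak, R. L. Jerrard, {\it Topological defects in the abelian Higgs model,} Discrete Contin. Dyn. Syst. 35 (2015) 1933--1968.
\bibitem{dPJM} M. del Pino, R. L. Jerrard, M. Musso, {\it Interface dynamics in semilinear wave equations,} Comm. Math. Phys. 373 (2020) 971--1009.
\bibitem{Du} X. Duan, {\it Hyperbolicity of the time-like extremal surfaces in Minkowski spaces,} arXiv preprint, 2017.
\bibitem{FNW} S. A. Fulling, F. J. Narcowich, R. M. Wald, {\it Singularity structure of the two-point function in quantum field theory in curved spacetime, II,} Ann. Physics 136 (1981) 243--272.
\bibitem{Ha} R. S. Hamilton, {\it Three-manifolds with positive Ricci curvature,} J. Differential Geom. 17 (1982) 255--306.
\bibitem{HL} Q. Han, F. Lin, {\it Elliptic partial differential equations,} 2nd ed., Courant Lecture Notes 1, Amer. Math. Soc., 2011.
\bibitem{Je} R. L. Jerrard, {\it Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space,} Anal. PDE 4 (2011) 285--340.
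\bibitem{Kr} H.-O. Kreiss, {\it Problems with different time scales for partial differential equations,} Comm. Pure Appl. Math. 33 (1980) 399--439.
\bibitem{St} A. Strominger, {\it Heterotic solitons,} Nuclear Phys. B 343 (1990) 167--184.
\bibitem{Stu} D. Stuart, {\it The geodesic approximation for the Yang--Mills--Higgs equations,} Comm. Math. Phys. 166 (1994) 149--190.
\bibitem{Ti} G. Tian, {\it Gauge theory and calibrated geometry, I,} Ann. of Math. 151 (2000) 193--268.
\bibitem{To} P. K. Townsend, {\it Supersymmetric extended solitons,} Phys. Lett. B 202 (1988) 53--57.
\end{thebibliography}

\end{document}
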